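\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=7em]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Af}{\mathbb{A}_{\mathrm f}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\rot}{\mathrm{rot}}
\newcommand{\tr}{\mathrm{trace}}
\newcommand{\GJ}{\Gamma^{\mathrm J}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\rJ}{\mathrm{J}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title{Formal Fourier Jacobi expansions without holomorphy}
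\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in degree at least $3$ every symmetric formal series of smooth Jacobi forms of uniform moderate growth converges to an automorphic function on the symplectic group. No differential equation is imposed, and no bound relates different terms of the series. In particular, automatic convergence holds for all automorphic forms in these degrees, including Siegel Maass forms. In degree $2$ we obtain the same conclusion if the coefficients of anisotropic, indefinite index grow polynomially.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Generating series in Kudla's program come with many visible symmetries, but with no evident reason to converge. This has led to the study of formal Fourier Jacobi expansions. In degree~$g$, weight~$0$, and level~$1$, these are series
\[
 \sum_{m\in\ZZ}\phi_m(Z),\qquad
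 \phi_m(X+iY)=\sum_{T_{gg}=m}c(T;Y)\exp\big(2\pi i\,\tr(TX)\big),
\]
formal in $m$, with the following properties.
\begin{enumerate}[(i)]
\item Each $\phi_m$ is invariant under the Jacobi group and has uniform moderate growth.
\item We have $c(U^{t}TU;Y)=c(T;UYU^{t})$ for all $U\in\GL_g(\ZZ)$.
\end{enumerate}

Suppose that the $\phi_m$ are holomorphic. After work of Aoki~\cite{Ao00} and of Ibukiyama, Poor, and Yuen~\cite{IPY}, convergence of such series in degree~$2$ was established for vector valued forms by Raum~\cite{Ra13} and Bruinier~\cite{Br13}. Bruinier and Raum~\cite{BR14} treated every degree $g\ge2$ and deduced Kudla's modularity conjecture for orthogonal Shimura varieties over~$\QQ$. There are now versions for arithmetic subgroups~\cite{BR24}, for tube domains~\cite{Po26}, and for unitary groups over CM fields~\cite{Ra26}. Pollack~\cite{Po24a} proved an analog for quaternionic cusp forms.

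In all of these results a first order differential equation reduces each Fourier coefficient to a finite amount of data. For a general automorphic form, however, indefinite $T$ contribute, the index $m$ takes both signs, and the $\phi_m$ need not lie in a finite dimensional space of Jacobi forms. See~\cite{BRR,RR} for the difficulties that this causes already in degree~$2$. Arithmetic generating series~\cite{GS,Sa} are not holomorphic either. It is therefore natural to ask whether automatic convergence is a feature of holomorphic functions at all. We find that it is not.

\begin{theorem}\label{thm:main}
Let $g\ge3$. Every formal Fourier Jacobi expansion of smooth Jacobi forms, of any weight and type, converges absolutely and locally uniformly together with all its derivatives. Its sum is automorphic for the Siegel modular group and has uniform moderate growth.
\end{theorem}

Weights may be vector valued and half integral. Neither the constants nor the exponents in the growth condition on $\phi_m$ are assumed to be uniform in~$m$. The precise statement is Theorem~\ref{thm:precise}. It also contains the next result, which includes the convergence theorem of~\cite{Ra13,Br13}.

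\begin{theorem}\label{thm:two}
For $g=2$, the conclusion of Theorem~\ref{thm:main} holds if and only if the Fourier coefficients of indefinite, $\QQ$-anisotropic index grow polynomially in the sense of Definition~\ref{def:tame}.
\end{theorem}

\subsection{Automorphic forms}

Fix an ideal $I$ of finite codimension in the center of the universal enveloping algebra.

\begin{corollary}\label{cor:automorphic}
Let $g\ge3$. A formal Fourier Jacobi expansion whose terms are annihilated by $I$ is the expansion of an automorphic form. The same holds for expansions with coefficients in an arbitrary complex vector space $W$, and their coefficients span a finite dimensional subspace of~$W$.
\end{corollary}

We also obtain a Sturm type bound that does not involve any eigenvalue.

\begin{corollary}\label{cor:sturm}
Let $g\ge3$, and fix a weight and a type. There is a number $m_1$ such that every automorphic function of this weight and type, and of uniform moderate growth, is determined by its Fourier Jacobi coefficients of index $|m|\le m_1$.
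\end{corollary}

\subsection{The proof}

Dimension counts are not available. We bound the Fourier coefficients directly, with a different argument for each kind of index.

If $T$ takes a bounded value at a vector of polynomial size, then symmetry bounds the $T$th coefficient in terms of finitely many~$\phi_m$. By theorems of Meyer and Cassels, this covers every $T$ that is not definite if $g\ge5$. For $g=3,4$ there are local obstructions. We remove them by an exact identity in a representation of an adelic Jacobi group. It is a quantitative form of the classical argument, used for example in~\cite{SS}, that a modular form whose Fourier indices are all divisible by a prime has additional symmetries.

For definite $T$ we use a maximum principle. Poor and Yuen~\cite{PY} obtained vanishing theorems by inspecting a holomorphic cusp form at the maximum of its invariant norm. We show that the resulting inequality requires only the weight and the location of the Fourier indices, and that it is stable under perturbation. The tool is a version of Jack's lemma~\cite{Ja} for arbitrary periodic functions. It bounds $\phi_m$ in terms of the $\phi_n$ with $n\ll\sqrt m$ and the coefficients treated before. The idea of iterating a quantitative Sturm bound along such a rapidly contracting sequence is due to Pollack~\cite{Po24a,Po24b}.

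\subsection{Final remarks}

Theorem~\ref{thm:main} is plainly false for $g=1$. We have not been able to decide whether it holds for $g=2$ without the condition in Theorem~\ref{thm:two}. We also claim no new case of Kudla's conjecture. For Chow valued series in higher signature, modularity of the individual Fourier Jacobi coefficients is open, and no convergence theorem supplies it.

Sections~\ref{sec:notation} to~\ref{sec:jacobi} contain definitions and preliminaries. In Section~\ref{sec:formal} we deduce the main theorem from two estimates, which are proved in Sections~\ref{sec:indefinite} and~\ref{sec:maximum}. The corollaries are derived in Section~\ref{sec:applications}.

\section{Notation}\label{sec:notation}

Throughout, $g\ge2$. Let $\Lambda=\ZZ^{2g}$ have symplectic basis $e_1,\dots,e_g,e_1^*,\dots,e_g^*$ with $\langle e_i,e_j^*\rangle=\delta_{ij}$. Put
\[
 L=\ZZ e_1+\dots+\ZZ e_g,\qquad e=e_g,\qquad
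 \Lambda_e=\{v\in\Lambda:\langle e,v\rangle=0\}.
\]
Let $G$ be the connected double cover of $\Sp_{2g}(\RR)$, with Lie algebra $\fg$, and let $\iota$ generate the kernel of the covering map. We write $K$, $\Gamma$, and $\GJ$ for the preimages in $G$ of $\mathrm U(g)$, of $\Sp_{2g}(\ZZ)$, and of the stabilizer of $e$ in $\Sp_{2g}(\ZZ)$.

For $v\in\RR^{2g}$ define $X_v\in\fg$ by $X_v(w)=\langle v,w\rangle v$, and set $u_v(t)=\exp(tX_v)$. The element $X_v$ depends linearly on $v\otimes v$, and $xu_v(t)x^{-1}=u_{xv}(t)$. Unipotent subgroups are lifted to $G$ by the exponential map. Let $\rN$ be the group of all $n(B)=\left(\begin{smallmatrix}1&B\\&1\end{smallmatrix}\right)$ with symmetric $B$. For $U\in\GL_g$, let $\rot(U)$ be a lift of $\left(\begin{smallmatrix}U&\\&U^{-t}\end{smallmatrix}\right)$.

Symmetric $g\times g$ matrices are regarded as forms on $L$, with $T(v,w)=v^tTw$ and $T[U]=U^tTU$. We put $\|T\|=1+\max|T_{ij}|$. We call $T$ isotropic if $T[v]=0$ for some $0\ne v\in L$. This includes all singular rational~$T$.

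For $x\in G$, let $\|x\|=\|x^{-1}\|$ be its operator norm on $\RR^{2g}$, and put $|v|_x=|x^{-1}v|$. Then $|\langle v,w\rangle|\le|v|_x|w|_x$. The right derivative attached to $D\in U(\fg)$ is denoted by $R(D)$. A smooth function $\phi$ on $G$ has \emph{uniform moderate growth} if there is $A$ such that $|R(D)\phi(x)|\ll_D\|x\|^A$ for all~$D$.

We fix finite dimensional unitary representations $\sigma$ of $K$ and $\rho$ of $\Gamma$, the latter with finite image. They are the weight and the type. Put $V=V_\sigma\otimes V_\rho$, and let $d$ be the order of $\rho(\Gamma)$.

We use the following consequence of B\'ezout's identity without comment. A nonzero vector $v$ of $\ZZ^n$ or of $\Lambda$ can be moved to a positive multiple of any given basis vector by an element of $\GL_n(\ZZ)$ or of $\Gamma$ whose norm is bounded polynomially in~$|v|$.

\section{Smooth Siegel modular forms}

\begin{definition}
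A smooth Siegel modular form is a function $F:G\to V$ of uniform moderate growth with $F(\gamma xk)=\rho(\gamma)\sigma(k)^{-1}F(x)$ for all $\gamma\in\Gamma$ and $k\in K$.
\end{definition}

Such a form has a Fourier expansion $F=\sum_Tc_T$, where
\begin{align}
 c_T(n(B)x)&=\exp\big(2\pi i\,\tr(TB)\big)\,c_T(x),\label{eq:character}\\
 c_T(\rot(U)x)&=\rho(\rot(U))\,c_{T[U]}(x)\qquad(U\in\GL_g(\ZZ)).\label{eq:symmetry}
\end{align}
The sum runs over those $T$ with $T[v]\in d^{-1}\ZZ$ for all $v\in L$. We call them \emph{indices}. For an index $T$, the matrix $2dT$ is integral.

\begin{definition}\label{def:tame}
Let $(c_T)$ be a family of smooth functions that satisfy~\eqref{eq:character}. A set $\cT$ of indices is \emph{tame}, with exponent $A\ge0$, if for every $D\in U(\fg)$
\[
 |R(D)c_T(x)|\ll_D\big(\|T\|\,\|x\|\big)^A\qquad(T\in\cT,\ x\in G).
\]
\end{definition}

\begin{lemma}\label{la:summation}
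If $\cT$ is tame with exponent $A$, then $\sum_{T\in\cT}\|T\|\,|R(D)c_T(x)|\ll_D\|x\|^{A'}$, where $A'$ depends only on $A$ and~$g$.
\end{lemma}

\begin{proof}
By~\eqref{eq:character}, multiplication by a monomial of degree $j$ in the entries of $T$ is a left derivative of order~$j$. At $x$, this is a combination of right derivatives with coefficients $O(\|x\|^{2j})$. Hence $|R(D)c_T(x)|\ll_{D,j}\|T\|^{A-j}\|x\|^{A+2j}$. Take $j>A+g^2+1$.
\end{proof}

\section{Smooth Jacobi forms}\label{sec:jacobi}

Like the Fourier Jacobi terms in~\cite{RR}, our Jacobi forms depend on all variables of a Siegel modular form.

\begin{definition}
A smooth Jacobi form of index $m\in d^{-1}\ZZ$ is a function $\phi:G\to V$ of uniform moderate growth such that
\[
 \phi(u_e(t)\gamma xk)=\exp(2\pi imt)\,\rho(\gamma)\sigma(k)^{-1}\phi(x)
 \qquad(t\in\RR,\ \gamma\in\GJ,\ k\in K).
\]
\end{definition}

It has a Fourier expansion $\sum_{T[e]=m}c_T$ with $c_T$ as in~\eqref{eq:character}. For each $v\in\Lambda_e$ we have $u_v(1)\in\GJ$, and therefore there is a further expansion
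\[
 \phi(u_v(t)x)=\sum_{n\in d^{-1}\ZZ}\phi^{v,n}(x)\exp(2\pi int).
\]

We measure growth by the height
\[
 h(x)=\max\Big(|e|_x^2,\ \max_{0\ne w\in\Lambda_e}|w|_x^{-2}\Big).
\]
It is left invariant under $\GJ$ and $u_e(\RR)$, and $1\le h(x)\le\|x\|^2$. Since $|e|_x|w|_x\ge1$ for $w\in\Lambda\setminus\Lambda_e$, we have
\begin{equation}\label{eq:shortest}
 |w|_x^{-2}\le h(x)\qquad\text{for all }0\ne w\in\Lambda.
\end{equation}

\begin{lemma}\label{la:reduction}
There is $C=C(g)$ with the following property. For $x\in G$ and $v\in\Lambda_e$, some $\delta\in\GJ$ satisfies $\delta v\in L$ and $\|\delta x\|\le C\big(h(x)(1+|v|_x)\big)^C$.
\end{lemma}

\begin{proof}
Choose $\gamma\in\Gamma$ such that $\gamma x$ lies in a fixed Siegel set. Then $\|\gamma x\|\asymp|e_1|_{\gamma x}^{-1}\le h(x)^{1/2}$ by~\eqref{eq:shortest}. Hence the integral vectors $\gamma e$ and $\gamma v$ are bounded polynomially in $h(x)(1+|v|_x)$. Move the first one to~$e$. Then use $\Sp_{2g-2}(\ZZ)$ to move the image of the second one in $\Lambda_e/\ZZ e$ into $\ZZ e_1$.
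\end{proof}

Taking $v=0$, we see that for every smooth Jacobi form $\phi$ there is $A_\phi$ with
\begin{equation}\label{eq:apriori}
 |R(D)\phi|\ll_Dh^{A_\phi}\qquad\text{for all }D.
\end{equation}

\section{Formal Fourier Jacobi expansions}\label{sec:formal}

\begin{definition}
A formal Fourier Jacobi expansion is a family $(\phi_m)_{m\in d^{-1}\ZZ}$, where $\phi_m$ is a smooth Jacobi form of index $m$, whose Fourier coefficients $c_T$ satisfy~\eqref{eq:symmetry}.
\end{definition}

From now on, $(\phi_m)$ denotes such an expansion. We record two consequences of its symmetry.

\begin{lemma}\label{la:small-values}
Let $C>0$. The set of indices $T$ for which there is $0\ne v\in L$ with $|T[v]|\le C$ and $|v|\le C\|T\|^C$ is tame. In particular, the set of isotropic indices is tame.
\end{lemma}

\begin{proof}
We may assume that $v$ is primitive. Choose $U\in\GL_g(\ZZ)$ of polynomial size with $Ue=v$. By~\eqref{eq:symmetry}, we have $|R(D)c_T(x)|=|R(D)c_{T[U]}(\rot(U)^{-1}x)|$. The right hand side is a Fourier coefficient of one of the finitely many $R(D)\phi_n$ with $|n|\le C$. This proves the first claim.

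An isotropic integral form has a nontrivial zero that is bounded polynomially in its coefficients. This follows from Cramer's rule for singular forms, and from~\cite{Ca} otherwise.
\end{proof}

\begin{lemma}\label{la:modes}
Let $m>0$ and $0\ne v\in\Lambda_e$.
\begin{enumerate}[(i)]
\item If the non-definite indices are tame with exponent $A$, then
\[
 \sum_{n\le0}(1+|n|)\,|\phi_m^{v,n}(x)|\ll\big(h(x)(1+|v|_x)\big)^{A''}
\]
uniformly in $m$, $v$, and $x$. The exponent $A''$ depends only on $A$ and~$g$.
\item If $v$ is primitive, then
$|\phi_m^{v,n}(x)|\le\sup\{|\phi_n(y)|:h(y)\le\max(|v|_x^2,h(x))\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\delta$ as in Lemma~\ref{la:reduction}, we have
\[
 \phi_m^{v,n}(x)=\rho(\delta)^{-1}\sum_{T[e]=m,\ T[\delta v]=n}c_T(\delta x).
\]
If $n\le0$, none of these $T$ is definite. Further, $|n|\ll\|T\|\,|\delta v|^2$ and $|\delta v|\le\|\delta x\|\,|v|_x$. So (i) follows from Lemmas~\ref{la:summation} and~\ref{la:reduction}.

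For (ii), choose $U\in\GL_g(\ZZ)$ with $U\delta v=e$, and put $\gamma=\rot(U)\delta$. By~\eqref{eq:symmetry}, the above expression equals $\rho(\gamma)^{-1}\phi_n^{\gamma e,m}(\gamma x)$. Its norm is at most $\sup_t|\phi_n(y_t)|$, where $y_t=\gamma u_e(t)x$. Now $|e|_{y_t}=|v|_x$, and~\eqref{eq:shortest} gives $|w|_{y_t}^{-2}\le h(u_e(t)x)=h(x)$ for all $0\ne w\in\Lambda$.
\end{proof}

\begin{theorem}\label{thm:precise}
Suppose that $g\ge3$, or that $g=2$ and the indefinite, anisotropic indices are tame. Then $\sum_mR(D)\phi_m$ converges absolutely and locally uniformly for every $D\in U(\fg)$, and $F=\sum_m\phi_m$ is a smooth Siegel modular form.
\end{theorem}

\begin{proof}
The non-definite indices are tame, by Theorem~\ref{thm:indefinite} if $g\ge3$ and by Lemma~\ref{la:small-values} if $g=2$. Apply Theorem~\ref{thm:definite} to $(\phi_m)$, and to the expansion $(\overline{\phi_{-m}})$ of weight $\bar\sigma$ and type $\bar\rho$. In view of~\eqref{eq:apriori}, we obtain one exponent $\alpha\ge\alpha_0$ such that $|\phi_m|\ll_mh^\alpha$ for all~$m$.

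Next we bound derivatives. Right translation by a fixed compact set changes $h$ by a bounded factor. So for $D$ of order at most $i\ge1$, for $j>i$, and for $0<\eta\le1$, the usual interpolation inequality on a unit ball gives
\[
 |R(D)\phi_m(x)|\ll_{D,j,m}\eta^{-i}h(x)^\alpha+\eta^{j-i}h(x)^{A_{\phi_m}}.
\]
Taking $\eta=h(x)^{-1/i}$ and $j$ large, we find $|R(D)\phi_m|\ll_{D,m}h^{\alpha+1}$.

Let $U_i\subset U(\fg)$ be the space of elements of order at most~$i$. The functions $x\mapsto(D\mapsto R(D)\phi_m(x))$ form a formal Fourier Jacobi expansion of weight $\sigma\otimes U_i^*$. Its non-definite indices are tame with the same exponent as before. A second application of Theorem~\ref{thm:definite} therefore yields
\[
 |R(D)\phi_m|\ll_D(1+|m|)^{2\alpha+4}h^{\alpha+1},
\]
now uniformly in~$m$. Multiplication by $m$ is a left derivative. As in Lemma~\ref{la:summation}, we conclude that $|R(D)\phi_m(x)|\ll_D(1+|m|)^{-2}\|x\|^{A}$ with $A$ independent of~$D$. This proves convergence and uniform moderate growth.

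The sum transforms correctly under $K$ and $\GJ$. Its Fourier coefficients are the $c_T$, so it also transforms correctly under $\rot(\GL_g(\ZZ))$. The last two groups generate~$\Gamma$.
\end{proof}

For a smooth Siegel modular form the set of all indices is tame. Theorems~\ref{thm:main} and~\ref{thm:two} thus follow from Theorem~\ref{thm:precise}. The next two sections do not use that theorem.

\section{Coefficients of indefinite index}\label{sec:indefinite}

\begin{theorem}\label{thm:indefinite}
If $g\ge3$, the set of non-definite indices is tame.
\end{theorem}

Given a prime $\ell$, we say that $T$ has property $(\ell,j)$ if there are $j$ vectors in $L$ whose Gram determinant with respect to $T$ does not lie in $\ell\ZZ_\ell$. For $\ell\nmid2d$, this means that $T$ has rank at least $j$ modulo~$\ell$. For $0\le j\le3$, let $\cT_j$ be the set of indefinite, anisotropic indices that have property $(\ell,j)$ for all $\ell\mid2d$ and property $(\ell,\min(j,2))$ for all $\ell\nmid2d$. These sets are stable under $\GL_g(\ZZ)$.

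\begin{proof}[Proof of Theorem~\ref{thm:indefinite}]
By Lemma~\ref{la:small-values}, it suffices to show that $\cT_0$ is tame. For $g\ge5$, this set is empty by Meyer's theorem.

In general, Lemma~\ref{la:bounded-value} shows that every $T\in\cT_3$ represents a bounded, nonzero number. Dietmann~\cite{Di} proved the following. If $Q$ is a nonsingular integral quadratic form in at least three variables, and if $Q[v]=n$ has an integral solution, then it has one that is bounded polynomially in $|n|$ and the coefficients of~$Q$. Hence $\cT_3$ is tame by Lemma~\ref{la:small-values}. Now apply Lemma~\ref{la:sieve} three times.
\end{proof}

\begin{lemma}\label{la:bounded-value}
Every $T\in\cT_3$ represents a positive number that is bounded in terms of~$d$.
\end{lemma}

\begin{proof}
Equip $L$ with the integral bilinear form $2dT$, and write $L_\ell=L\otimes\ZZ_\ell$. If $\ell\nmid2d$, then $L_\ell$ contains a unimodular plane. So it represents every unit, and every unit is the spinor norm of an element of $\SO(L_\ell)$.

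If $\ell\mid2d$, then $L_\ell$ contains a ternary lattice whose determinant has bounded valuation. There are finitely many of these up to isometry. A nondegenerate ternary space over $\QQ_\ell$ represents every square class, with at most one exception. Hence there is $k=k(d)$ such that $L_\ell$ represents all nonzero elements of $\ell^k\ZZ_\ell$ outside one square class. Every square class is a product of two non-exceptional ones. It is therefore the spinor norm of a product of two reflections, and this product can be chosen to map $L_\ell$ into $\ell^{-2k-2}L_\ell$.

Put $n_0=\prod_{\ell\mid2d}\ell^{k+\epsilon_\ell}$, where $\epsilon_\ell\in\{0,1\}$ is chosen so that the parity of the valuation excludes the exceptional class. Every $L_\ell$ represents $n_0$. By the Hasse Minkowski theorem, some $w\in L\otimes\QQ$ has norm~$n_0$. By Witt's theorem, there is a finite adelic rotation $(y_\ell)$ with $y_\ell w\in L_\ell$ for all~$\ell$.

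The rational spinor norm of an indefinite space of dimension at least $3$ is surjective~\cite[101:8]{OM}. After rotating $w$, we may thus assume that all $y_\ell$ have unit spinor norm. After multiplying them by the rotations found above, we may assume that they have trivial spinor norm and that $y_\ell w\in c^{-1}L_\ell$, where $c=(2d)^{2k+2}$. Strong approximation for the spinor kernel~\cite[104:4]{OM} provides a rational rotation $y$ with $cyw\in L$. This vector has norm $c^2n_0$.
\end{proof}

\begin{lemma}\label{la:sieve}
Let $g\ge3$ and $0\le j\le2$. If $\cT_{j+1}$ is tame, then so is $\cT_j$.
\end{lemma}

\begin{proof}
Fix $T\in\cT_j$. We call a quantity \emph{small} if it is at most $C\|T\|^C$, with $C$ depending only on $g$ and~$\rho$. Since $T$ is anisotropic, its restriction to any sublattice is nondegenerate.

\emph{Step 1: Choice of a plane.}
Orthogonalization yields small vectors on which $T$ is positive and small vectors on which it is negative. Adding multiples of these, we find small vectors of either sign in any residue class of small modulus. We can therefore choose small $v_1,v_2\in L$ with $T[v_1]>0>T[v_2]$ such that the following holds. For every prime $\ell$, there is a subset $A_\ell\subseteq\{v_1,v_2\}$ with Gram determinant outside $\ell\ZZ_\ell$, which has $j$ elements if $\ell\mid2d$ and $\min(j,1)$ elements otherwise. Indeed, for $\ell\mid2d$ this is ensured by a congruence modulo $(2d)^3$. Once $v_1$ is chosen, the other primes impose a condition on $v_2$ modulo $\ell$, and only if $\ell\mid dT[v_1]$.

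After a small change of basis, we may assume that $v_1$ and $v_2$ lie in $L'=\ZZ e_2+\dots+\ZZ e_g$. Here we use $g\ge3$. Let $M=T|_{L'}$ and $f=e_1$. Let $S$ consist of the primes that divide $2d$ or the Gram determinant of $v_1,v_2$ with respect to $2dT$. For $\ell\in S$ and any form $T'$ extending $M$, put
\[
 z_\ell(T')=\det\big(2dT'|_{A_\ell\cup\{f\}}\big),\qquad
 \nu_\ell(T')=\frac{\det(T'|_{A_\ell\cup\{f\}})}{\det(M|_{A_\ell})}.
\]
The difference $\nu_\ell(T')-T'[f]$ is a polynomial in the $T'(f,a)$ with $a\in A_\ell$. By construction,
\begin{equation}\label{eq:better}
 \nu_\ell(T')\notin\ell\ZZ_\ell\text{ for all }\ell\in S
 \quad\Longrightarrow\quad
 T'\text{ is isotropic or }T'\in\cT_{j+1},
\end{equation}
for every index $T'$ that extends~$M$. Put $k_\ell=1+\mathrm{ord}_\ell\,z_\ell(T)$ and $q=\prod_{\ell\in S}\ell^{k_\ell}$. As there are at most four different sets $A_\ell$, the integer $q$ is small.

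\emph{Step 2: An adelic representation.}
The pointwise stabilizer of $L'$ in $\Sp_{2g}$ is $\rJ=\SL_2\ltimes\rH$. The factor $\SL_2$ acts on the plane spanned by $f$ and $e_1^*$. The unipotent radical $\rH$ is generated by $\rN\cap\rH$ and the elements $\rot(U_\lambda)$. Here $\lambda$ lies in the span of $L'$, and $U_\lambda$ fixes $L'$ and sends $f$ to $f+\lambda$. A tilde will indicate preimages under the covering map. The function
\[
 \phi_M=\sum_{T'|_{L'}=M}c_{T'}
\]
is a Fourier coefficient of $\phi_{M[e]}$ along the center of $\rH(\RR)$. So it is equivariant for $\widetilde\rJ(\ZZ)$.

Let $\cV$ be the space of smooth functions $G\to V$ that transform like $\phi_M$ under the center of $\rH(\RR)$, and that are invariant under $\Delta\cap\widetilde\rJ(\QQ)$ for some subgroup $\Delta\subseteq\Gamma$ of finite index. The group $\widetilde\rJ(\QQ)$ acts by $(\pi(y)\psi)(x)=\psi(y^{-1}x)$.

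Every subgroup of finite index in $\Sp_{2g}(\ZZ)$ is a congruence subgroup~\cite{BMS}. Hence the completion of $\widetilde\Sp_{2g}(\QQ)$ with respect to the groups $\Delta$ is a central extension of $\Sp_{2g}(\Af)$ whose kernel is generated by~$\iota$. By strong approximation, $\pi$ extends to a smooth representation of $\widetilde\rJ(\Af)$. Likewise, $\rho$ extends to the closure of~$\Gamma$. The groups $\widetilde\rJ(\QQ_\ell)$ for distinct $\ell$ commute, because $\rJ(\QQ_\ell)$ has no character of order~$2$.

Every $\psi\in\cV$ has a Fourier expansion $\sum\psi_{T'}$ over rational $T'$ that extend $M$ and have bounded denominators. For $B$ with entries in $\QQ_\ell$, the operator $\pi(n(B))$ multiplies $\psi_{T'}$ by $\chi_\ell(\tr(T'B))$, where $\chi_\ell$ is a character of $\QQ_\ell$ with kernel~$\ZZ_\ell$. Thus the $\ell$-adic closure of $\{T':\psi_{T'}\ne0\}$ is the spectrum of $\psi$ under $\rN(\QQ_\ell)$. Let $\cV_\ell(k)$ be the space of those $\psi$ on whose spectrum $z_\ell$ takes values in $\ell^k\ZZ_\ell$. We have $\phi_M\in\cV_\ell(0)$.

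\emph{Step 3: An identity.}
Let $P_\ell$ multiply $\psi_{T'}$ by $\chi_\ell(\nu_\ell(T')/\ell)$. Then
\[
 P_\ell=\pi(u_f(1/\ell))\,C_\ell,
\]
where $u_f(1/\ell)$ is placed at $\ell$, and where $C_\ell$ multiplies $\psi_{T'}$ by an $\ell$-adically locally constant function of the $T'(f,a)$, $a\in A_\ell$, of absolute value~$1$. On any given $\psi$, the operator $C_\ell$ agrees with a finite linear combination of operators $\pi(n(fa^t+af^t))$ with $a$ in the $\QQ_\ell$-span of~$A_\ell$. In particular, it preserves~$\cV$.

For $\kappa\in\widetilde\SL_2(\ZZ_\ell)$, the operator $[\kappa]=\rho(\kappa)\pi(\kappa)$ fixes $\phi_M$. By the Cartan decomposition, there are $\kappa_\ell,\kappa_\ell'\in\widetilde\SL_2(\ZZ_\ell)$ such that $t_\ell=\kappa_\ell u_f(1/\ell)\kappa_\ell'$ lies above $\mathrm{diag}(\ell^{-1},\ell)$. Put
\[
 s_\ell=[\kappa_\ell]P_\ell[\kappa'_\ell]=\rho(\kappa_\ell\kappa'_\ell)\,\pi(t_\ell)\,C'_\ell,
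 \qquad C'_\ell=\pi(\kappa'_\ell)^{-1}C_\ell\,\pi(\kappa'_\ell).
\]
On each vector, $C_\ell'$ is a combination of elements of $\rN(\QQ_\ell)\rot(U_a)$ with $a$ in the $\QQ_\ell$-span of~$A_\ell$. These preserve $\cV_\ell(k)$, since $z_\ell(T'[U_a])=z_\ell(T')$. The action of $t_\ell$ on the spectrum multiplies $z_\ell$ by $\ell^2$. Therefore $s_\ell\cV_\ell(k)\subseteq\cV_\ell(k+2)$. Operators attached to other primes commute with those attached to $\ell$, and they preserve $\cV_\ell(k)$.

We have $(1-s_\ell)\phi_M=[\kappa_\ell](1-P_\ell)\phi_M$. Summing geometric series, we obtain
\begin{equation}\label{eq:identity}
 \Psi:=\prod_{\ell\in S}(1-s_\ell^{k_\ell})\,\phi_M
 =\sum_{0\le i_\ell<k_\ell}\ \prod_{\ell\in S}\big(s_\ell^{i_\ell}[\kappa_\ell]\big)\,\Xi,
 \qquad\Xi=\prod_{\ell\in S}(1-P_\ell)\,\phi_M.
\end{equation}
The sum has at most $q$ terms. The difference $\Psi-\phi_M$ lies in $\sum_\ell\cV_\ell(2k_\ell)$, and $z_\ell(T[U_\mu])\equiv z_\ell(T)$ modulo $q$ for $\mu\in qL'$. Hence
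\begin{equation}\label{eq:recover}
 \Psi_{T[U_\mu]}=c_{T[U_\mu]}\qquad\text{for all }\mu\in qL'.
\end{equation}

\emph{Step 4: Estimates.}
For $\psi\in\cV$ and $x\in G$, let $\|\psi\|_x^2$ be the mean of $|\psi(yx)|^2$ over $y$ in $\rH(\RR)$ modulo a lattice. For $y\in\widetilde\rJ(\QQ)$ we have $\|\pi(y)\psi\|_x=\|\psi\|_{y^{-1}x}$. Call an invertible operator an isometry if it preserves all of these seminorms. By density of the rational points, $\rH(\Af)$ acts by isometries, and $\widetilde\rJ(\Af)$ normalizes the group of isometries. Each $\psi$ is a finite sum of eigenvectors of $C_\ell$ with disjoint spectra under $(\rN\cap\rH)(\QQ_\ell)$. These are orthogonal, so that $C_\ell$ is an isometry.

Consequently, for every $\gamma\in\widetilde\SL_2(\ZZ)$, identity~\eqref{eq:identity} expresses $\pi(\gamma)\Psi$ as a sum of at most $q$ terms, each of which is an isometry applied to some $\pi(y)\Xi$. Here $y\in\widetilde\SL_2(\Af)$ has denominators dividing~$q$.

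We claim that $y$ can be replaced by a rational element of small norm. The factor by which $c_{T'}$ is multiplied in $\Xi$ depends only on $2dT'$ modulo a small integer. So $\Xi$ is a combination of translates $\pi(n(B))\phi_M$ by rational matrices $B$ with a small common denominator. Hence there is a small $N_1$, divisible by~$4$, such that every element of $\widetilde\SL_2(\widehat\ZZ)$ that is congruent to $1$ modulo $N_1$ acts on each of these translates by $1$ or by $\rho(\iota)$. Squares of such elements fix $\Xi$. Modulo $\iota$, they generate a group that contains the principal congruence subgroup of level $2N_1$. By the Hermite normal form, $y$ is a small rational element times an element of $\widetilde\SL_2(\widehat\ZZ)$. The latter is congruent modulo $2N_1$ to a small element of $\SL_2(\ZZ)$. This proves the claim.

All our operators commute with $R(D)$. By~\eqref{eq:better}, we have $|R(D)\Xi|\le2^{|S|}\Theta\le q\Theta$, where $\Theta$ is the sum of $|R(D)c_{T'}|$ over all indices that are isotropic or lie in $\cT_{j+1}$. This function is left invariant under $\rN(\RR)$ and $\rot(\GL_g(\ZZ))$. The hypothesis and Lemmas~\ref{la:small-values} and~\ref{la:summation} thus give $\|R(D)\Xi\|_x\ll_Dq\|x\|^{A'}$. Taking $\gamma\in u_f(\ZZ)$ above, we conclude that
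\[
 \sup_{t\in\RR}\|R(D)\Psi\|_{u_f(t)x}\ll_D\big(\|T\|\,\|x\|\big)^{A},
\]
with $A$ independent of $T$ and~$D$.

Average the square of the seminorm over $t$, apply Parseval's identity along $\rN$, and keep only the terms in~\eqref{eq:recover}. Their indices are distinct, since $M$ is nondegenerate. By~\eqref{eq:symmetry}, the sum over $\mu$ unfolds, and we get
\[
 q^{1-g}\int_{L'\otimes\RR}\big|R(D)c_T(\rot(U_\lambda)x)\big|^2\,d\lambda
 \ll_D\big(\|T\|\,\|x\|\big)^{2A}.
\]
Given $x_0$, restrict to $|\lambda|\le\|x_0\|^{-2}$ and integrate over $x\in x_0\Omega$, where $\Omega$ is a fixed, sufficiently large compact set. This bounds the $L^2$-norm of every $R(D)c_T$ on the unit ball around $x_0$ by a constant times a fixed power of $\|T\|\,\|x_0\|$. Sobolev's inequality finishes the proof.
\end{proof}

\section{A maximum principle for smooth Jacobi forms}\label{sec:maximum}

\begin{theorem}\label{thm:definite}
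Let $g\ge2$, and suppose that the non-definite indices are tame with exponent~$A$. There are $\alpha_0=\alpha_0(g,A)$ and $m_0=m_0(g,A,\sigma)$ with the following property. If $\alpha\ge\alpha_0$ and $|\phi_n|\ll h^\alpha$ for $0<n\le m_0$, then
\[
 |\phi_m(x)|\ll(1+m)^{2\alpha+2}h(x)^\alpha
\]
uniformly in $m>0$ and $x\in G$.
\end{theorem}

The proof uses Lemmas~\ref{la:jack}, \ref{la:decomposition}, and~\ref{la:barrier}, which we postpone to the end of this section. We first fix notation. Let $m\ge1$ and $x\in G$. Write $v\in\Lambda_e\otimes\RR$ as $v=\bar v+\xi e$, with $\bar v$ orthogonal to $e$ for $|\cdot|_x$. Put
\[
 q_x(v)=|\bar v|_x^2+m\xi^2,\qquad
 H(x)=\max_w|\bar w|_x^{-2},\qquad
 E_s(x)=m^s+\sum_w|\bar w|_x^{-2s},
\]
where $w$ runs over the nonzero elements of $\Lambda_e/\ZZ e$, and $s\ge g$. This lattice has covolume~$1$, so that $H\gg1$. A packing argument gives $E_s\asymp_s(m+H)^s$. Both $H$ and $E_s$ are left invariant under $\GJ$. If $|e|_x=r$ and $r_*=\max(r^2,r^{-2})$, then
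\begin{equation}\label{eq:heights}
 r_*\le h(x)\le\max(r_*,H(x)),\qquad H(x)\le4h(x)^3,\qquad|v|_x^2\le r_*q_x(v).
\end{equation}
For the middle inequality, observe that $\Lambda_e$ contains a plane lattice of covolume $rH^{-1/2}$, and hence a nonzero vector of squared length at most $2rH^{-1/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:definite}]
Fix $s=g+2A''+2$, with $A''$ as in Lemma~\ref{la:modes}, and set $\alpha_0=4s$. Write $B(n)=\sup|\phi_n|/h^\alpha$. We shall find $C_1=C_1(g,s,\sigma)\ge1$ such that
\begin{equation}\label{eq:recursion}
 B(m)\ll m^{\alpha+1/2}\,\mu+m^s,\qquad\mu=\max_{0<n\le C_1\sqrt m}B(n),
\end{equation}
for all $m\ge1$. This implies the theorem with $m_0=4C_1^2$. Indeed, all $B(m)$ are then finite by induction. Put $\beta=2\alpha+2$. If $B_0\ge1$ and $B(n)\le B_0(1+n)^\beta$ for all $n<m$, where $m>m_0$, then~\eqref{eq:recursion} gives $B(m)\ll B_0m^{\beta-1/2}$. So the bound propagates beyond a threshold that is independent of~$B_0$.

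To prove~\eqref{eq:recursion}, we may assume that $\mu<\infty$. Fix $r>0$. On the set $G_r=\{x:|e|_x=r\}$ consider
\[
 W=a+bE_s+\varepsilon E_{s'},\qquad
 a=C_2m^{\alpha+1/2}r_*^\alpha\mu,\qquad b=C_2r_*^s.
\]
The constant $C_2$, which is independent of $m$ and $r$, and the number $\varepsilon>0$ will be chosen below. We take $s'>\max(g,A_{\phi_m})$. By Lemma~\ref{la:reduction} and~\eqref{eq:heights}, the function $H$ is proper on $\GJ\backslash G_r$. Hence $|\phi_m|/W$ attains a maximum $\theta$ at some $x_0\in G_r$. We claim that $\theta\le1$, and we may assume that $p=|\phi_m(x_0)|>0$. Until the claim is proved, $q$, $H$, $E_s$, $E_{s'}$, and $W$ are evaluated at~$x_0$.

Set $\partial_v\phi_m=(2\pi i)^{-1}\frac{d}{dt}\phi_m(u_v(t)x_0)|_{t=0}$. Let $b_0=e/\sqrt m,b_1,\dots,b_{2g-2}$ be an orthonormal basis for~$q$. Then $\partial_{b_0}\phi_m=\phi_m(x_0)$. The vectors $x_0^{-1}b_i$ with $i\ge1$ form a real orthonormal basis of a complex subspace of $\RR^{2g}=\mathbb C^g$. Therefore $\sum_{i\ge1}X_{x_0^{-1}b_i}$ is an element of operator norm $1$ in the Lie algebra of~$K$. With $v_j$ and $w_j$ as in Lemma~\ref{la:decomposition}, we infer that
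\begin{equation}\label{eq:weight}
 \Big|\sum_jw_j\partial_{v_j}\phi_m\Big|=\Big|\sum_i\partial_{b_i}\phi_m\Big|\le\kappa p,
\end{equation}
where $\kappa$ depends only on~$\sigma$.

The curves $u_{v_j}(t)x_0$ stay in $G_r$. Apply Lemma~\ref{la:jack} to $\phi_m$ along these curves, with majorant $\theta W$ and with thresholds $N_0=N$ and $N_j=0$ for $j\ge1$. Multiply by $w_j$ and add. By Lemma~\ref{la:barrier}, and since $\sum w_jq(v_j)=2g-1$, the integrals contribute at most $\lambda p$, where
\[
 \lambda=(2g-1)\big(c_sbE_s+c_{s'}\varepsilon E_{s'}\big)/W.
\]
Choose $N=(\kappa+1+\lambda)/w_0$. Comparison with~\eqref{eq:weight} then gives
\begin{equation}\label{eq:sturm}
 p\le2\sum_jw_j\sum_{n<N_j}(N_j-n)\,|\phi_m^{v_j,n}(x_0)|.
\end{equation}

We have to bound $N$ independently of~$s'$. By Lemma~\ref{la:decomposition},
\[
 N\le4(\kappa+1+\lambda)\sqrt{m/H}.
\]
Since $\lambda\le(2g-1)(c_s+c_{s'})$, there is $H_1$, independent of $\varepsilon$, such that $H>H_1$ implies $N\le1/d$. Take $\varepsilon$ so small that $c_{s'}\varepsilon E_{s'}\le bE_s$ at all points with $H\le H_1$. Then $N\le1/d$ or $\lambda\le(2g-1)(c_s+1)$. In either case $N\le C_1\sqrt m$. Moreover,
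\begin{equation}\label{eq:alternative}
 N>1/d\quad\Longrightarrow\quad H\ll m\ \text{ and }\ w_0N\ll1.
\end{equation}

Consider first the terms with $n\le0$ in~\eqref{eq:sturm}. By Lemma~\ref{la:decomposition} and~\eqref{eq:heights}, each of $w_j$, $N$, $h(x_0)$, and $1+|v_j|_{x_0}$ is $O(r_*(m+H))$. By Lemma~\ref{la:modes}(i), these terms contribute $O((r_*(m+H))^s)$. This is at most $bE_s$ if $C_2$ is large.

Terms with $n>0$ occur only for $j=0$ and $N>1/d$, and there are at most $dN$ of them. By~\eqref{eq:alternative}, both $h(x_0)$ and $|v_0|_{x_0}^2$ are then $O(mr_*)$. By Lemma~\ref{la:modes}(ii), these terms contribute $O(\sqrt m\,\mu\,(mr_*)^\alpha)$. This is at most $a$ if $C_2$ is large.

Hence $\theta W=p\le a+bE_s\le W$, which proves the claim. Letting $\varepsilon\to0$, we obtain $|\phi_m|\le a+bE_s$ on all of~$G_r$. By~\eqref{eq:heights}, the right hand side is $O(m^{\alpha+1/2}\mu h^\alpha+m^sh^{4s})$. This is~\eqref{eq:recursion}.
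\end{proof}

It remains to prove the three lemmas. The first one reduces to Jack's lemma~\cite{Ja} if $W$ is constant and $f_n=0$ for $n<N$.

\begin{lemma}\label{la:jack}
Let $f(t)=\sum_nf_n\exp(2\pi int)$ be a smooth, periodic function with values in~$V$. Let $W$ be smooth and bounded on $\RR$, with $|f|\le W$ and $|f(0)|=W(0)>0$. Then for every real $N$,
\begin{multline*}
 \mathrm{Re}\Big(\frac{f'(0)}{2\pi i},\frac{f(0)}{|f(0)|}\Big)
 \ge N|f(0)|-2\sum_{n<N}(N-n)|f_n|\\
 -\frac1{2\pi^2}\int_0^\infty\big(W(t)+W(-t)-2W(0)\big)\frac{dt}{t^2}.
\end{multline*}
\end{lemma}

\begin{proof}
Since $\int_0^\infty(2-2\cos2\pi\nu t)\,t^{-2}dt=2\pi^2|\nu|$, we have
\[
 2\pi^2\sum_n|n-N|f_n
 =\int_0^\infty\big(2f(0)-f(t)\exp(-2\pi iNt)-f(-t)\exp(2\pi iNt)\big)\frac{dt}{t^2}.
\]
Pair this with the unit vector $f(0)/|f(0)|$ and take real parts. The bracket becomes at least $2W(0)-W(t)-W(-t)$. Finally, write $|n-N|=(n-N)+2\max(N-n,0)$.
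\end{proof}

\begin{lemma}\label{la:decomposition}
Let $(b_i)$ be an orthonormal basis for $q=q_x$, and put $H=H(x)$. There are $O(1)$ nonzero vectors $v_0,v_1,\ldots\in\Lambda_e$ and numbers $w_j>0$ with $\sum_jw_j\,v_j\otimes v_j=\sum_ib_i\otimes b_i$, such that $v_0$ is primitive and
\[
 w_0^{-1}\le4\sqrt{m/H},\qquad q(v_j)\ll m+H,\qquad w_j\ll1+H.
\]
The implied constants depend only on~$g$.
\end{lemma}

\begin{proof}
Let $v_0$ be a shortest nonzero vector for $q$, and put $w_0=1/(2q(v_0))$. Since $\Lambda_e$ contains a plane lattice of $q$-covolume $\sqrt{m/H}$, we have $q(v_0)\le2\sqrt{m/H}$.

In a suitable orthonormal basis $(f_i)$, the tensor $\sum b_i\otimes b_i-w_0v_0\otimes v_0$ is $\mathrm{diag}(\frac12,1,\dots,1)$. This is a strictly positive combination of the squares of the vectors $f_i$ and $f_i\pm f_k$, and these squares span all symmetric tensors. So it remains a positive combination if each of these vectors is moved by at most some $\eta=\eta(g)>0$.

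The symplectic form identifies $\Lambda_e/\ZZ e$ isometrically with its dual. By transference, its covering radius is $O(\sqrt H)$. The covering radius $\varrho$ of $(\Lambda_e,q)$ thus satisfies $\varrho^2\ll m+H$. For $v_1,v_2,\dots$ take lattice vectors closest to $\varrho/\eta$ times the above vectors. Taking traces gives $\sum w_jq(v_j)=2g-1$. The last bound follows, because $q(v_j)\ge\min(m,H^{-1})$.
\end{proof}

\begin{lemma}\label{la:barrier}
Let $v\in\Lambda_e$ satisfy $q_x(v)\ll m+H(x)$, and put $E(t)=E_s(u_v(t)x)$. Then $E$ is smooth and bounded, and
\[
 \int_0^\infty\big(E(t)+E(-t)-2E(0)\big)\frac{dt}{t^2}\le c_s\,q_x(v)\,E(0),
\]
with $c_s$ independent of $m$, $x$, and~$v$.
\end{lemma}

\begin{proof}
Put $\tau=|\bar v|_x^2\le q_x(v)$. If $\tau=0$, then $E$ is constant. Otherwise, note that the length of $\bar w$ at $u_v(t)x$ is $|\bar w-t\langle v,w\rangle\bar v|_x$, and that $|\langle v,w\rangle|\le|\bar v|_x|\bar w|_x$. Its square is therefore $|\bar w|_x^2(1+a_1t+a_2t^2)$ with $|a_1|\le2\tau$ and $0\le a_2\le\tau^2$. For $|t|\le1/(4\tau)$ we obtain $|E''(t)|\ll_s\tau^2E(0)$. This range contributes $O_s(\tau E(0))$ to the integral.

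If $\langle v,w\rangle=0$, the length of $\bar w$ does not depend on~$t$. Otherwise $|\langle v,w\rangle|\ge1$, and the length is at least $\tau^{-1/2}$ for every~$t$. Hence $H(u_v(t)x)\le\max(H(x),\tau)\ll m+H(x)$, so that $E(t)\ll_sE(0)$ for all~$t$. The remaining range thus also contributes $O_s(\tau E(0))$.
\end{proof}

\section{Automorphic forms and generating series}\label{sec:applications}

We use two theorems of Harish-Chandra~\cite{HC}. A $K$-finite function of moderate growth that is annihilated by $I$ has uniform moderate growth. The space $\mathcal A$ of smooth Siegel modular forms annihilated by $I$ has finite dimension. By the first of these, ordinary moderate growth of the individual terms suffices in Corollary~\ref{cor:automorphic}.

An expansion with coefficients in $W$ is a family $(\phi_m)$ satisfying~\eqref{eq:symmetry}, where $\phi_m$ lies in the algebraic tensor product of $W$ with the space of smooth Jacobi forms of index~$m$. No topology on $W$ is involved.

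\begin{proof}[Proof of Corollary~\ref{cor:automorphic}]
In Theorem~\ref{thm:precise} we may differentiate termwise, so that the sum lies in $\mathcal A$. Now consider an expansion with coefficients in~$W$. Each linear functional $\lambda$ on $W$ yields some $F_\lambda\in\mathcal A$. Choose a basis of the dual of $\mathcal A$ that consists of components of values of Fourier Jacobi coefficients, and let $(F_i)$ be the dual basis of~$\mathcal A$. The same values of the given expansion are vectors $w_i\in W$, and $F_\lambda=\sum_i\lambda(w_i)F_i$ for every~$\lambda$. Hence the given expansion is that of $\sum_iF_i\otimes w_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sturm}]
Suppose that there is no such~$m_1$. Then there are smooth Siegel modular forms $F_j$, points $x_j$, and indices $n_j$ of strictly increasing absolute value with the following property. The Fourier Jacobi coefficients of $F_j$ vanish for $|m|<|n_j|$, and the one of index $n_j$ does not vanish at~$x_j$. For any scalars $\lambda_j$, the sum $\sum_j\lambda_jF_j$ defines a formal Fourier Jacobi expansion $(\phi_m)$. Choose the $\lambda_j$ recursively such that $|\phi_{n_j}(x_j)|>j\|x_j\|^j$. By Theorem~\ref{thm:precise}, there is $A$ with $|\phi_m(x)|\ll\|x\|^A$ uniformly in~$m$. This is a contradiction.
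\end{proof}

\end{document}
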